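\documentclass[10pt,a4paper]{article}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\om}{\omega}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Interlacing, Wronskian minors and soliton resolution for the Degasperis-Procesi and Novikov equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove soliton resolution for the Degasperis-Procesi and Novikov equations on
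the line. If the initial momentum $u-u_{xx}$ is any finite positive measure,
then the solution differs from a finite or infinite train of peakons by a term
that tends to zero in $W^{1,1}(\R)$. For the Degasperis-Procesi equation we also
allow a negative part of the momentum, located to the left of the positive
part. We give the speeds and phases of the peakons explicitly, and we show that
every summable train of positive peakons with distinct speeds occurs. Earlier
results concern finite sums of peakons and small perturbations of well
separated peakons.

Both equations have a spectral problem of order three. As
Delvaux and L\'opez do for high order recursions, we study the characteristic
function together with the minor of the next order, whose zeros lie on the
opposite half-line. This yields interlacing, and it shows that the norming
constants stay nondegenerate when a solution splits into distant
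pieces.\smallskip

\textbf{Keywords:} Soliton resolution, peakon, Degasperis-Procesi equation,
Novikov equation, cubic string, Wronskian minor, interlacing, normal
family.\smallskip

\textbf{MSC 2020:} Primary 37K40; Secondary 35B40, 35Q51, 34L05.
\end{abstract}

\setcounter{tocdepth}{2}\tableofcontents

\section{Introduction}

Let $u(x,t)$ be a real function of $x\in\R$ and $t\geq 0$, with momentum
$m=u-u_{xx}$. We consider the Degasperis-Procesi equation \cite{DP,DHH}
\begin{equation}\tag{DP}
m_t+um_x+3u_xm=0
\end{equation}
and the Novikov equation \cite{Nov,HW}
\begin{equation}\tag{N}
m_t+u^2m_x+3uu_xm=0.
\end{equation}
We write $m=2\om$ and allow $\om=\om(t)$ to be a finite signed measure. Thus
$u(\cdot,t)=u_{\om(t)}$, where
\[
u_\om(x):=\int e^{-|x-y|}\ud\om(y).
\]
The equations are then read in their nonlocal form
\begin{equation}\label{weak}
u_t+u^du_x=\mathcal N(u):=-(1-\partial_x^2)^{-1}P,
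\end{equation}
with $d=1$, $P=\frac32(u^2)_x$ for (DP), and $d=2$,
$P=(u^3+\frac32uu_x^2)_x+\frac12u_x^3$ for (N). By a \emph{solution} we mean a
distributional solution $u\in C([0,\infty);W^{1,1}(\R))$ of \eqref{weak} such
that the total variation of $\om(t)$ is bounded on bounded time intervals. For
well-posedness results of this kind see Escher-Liu-Yin \cite{ELY} and Wu-Yin
\cite{WY}; we include what we need in Prop.~\ref{prop:flow}.

The solitons of both equations are the \emph{peakons} $p(c)e^{-|x-ct-\xi|}$,
with amplitude
\[
p(c)=c\quad(c\neq0)\ \text{ for (DP)},\qquad
p(c)=\sqrt c\quad(c>0)\ \text{ for (N)}.
\]
The soliton resolution conjecture predicts here that a global solution breaks up
into peakons, with nothing left over. For (DP) this was observed numerically by
Holm and Staley \cite{HS}. For the Camassa-Holm equation, whose spectral problem
has order two, the corresponding conjecture of McKean \cite{McK} was proved by
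Eckhardt and Teschl \cite{ET1,ET2}.

For (DP) and (N), the case of finitely many peakons was solved explicitly by
Lundmark-Szmigielski and by Hone-Lundmark-Szmigielski, through the discrete
cubic string and its dual:

\begin{theorem}\label{theorem:finite} (See \cite{LS,HLS}:)
If $\om(0)$ is a sum of $n$ positive point masses, then $u$ is asymptotic for
$t\to\infty$ to a sum of $n$ peakons with distinct speeds.
\end{theorem}

For more general data, Molinet \cite{Mol} obtains asymptotic stability of the
(DP) peakon within the class of nonnegative momenta. Palacios \cite{Pal1,Pal2}
obtains it for (N), both for one peakon and for well separated ordered trains.
Khorbatly and Molinet \cite{KM} prove orbital stability of antipeakon-peakon
profiles for (DP). All these results are perturbative. The Riemann-Hilbert
approach of Boutet de Monvel and Shepelsky \cite{BS} applies on a nonzero
background, where the solitons are smooth. We refer to \cite{LSsurvey} for a
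survey. To our knowledge the conjecture has remained open for general data, even
for smooth, compactly supported, nonnegative momenta. We will prove it in the
following class.

\begin{definition}\label{def:adm}
For (DP), an \emph{admissible measure} is a difference $\om=\om_+-\om_-$ of two
given finite positive measures such that $x\leq y$ for all $x\in\supp\om_-$ and
$y\in\supp\om_+$. For (N) we also require $\om_-=0$. We put
\[
|\om|:=\om_++\om_-,\qquad \|\om\|:=|\om|(\R),\qquad
\ell(\om):=\sup_x|\om|([x,x+1]).
\]
We call $\om$ \emph{discrete} if the supports of $\om_\pm$ are finite and
disjoint.
\end{definition}

Weak convergence (against bounded continuous functions) and vague convergence
(against compactly supported ones) will always refer to $\om_+$ and $\om_-$
separately. We allow a common atom of $\om_\pm$ so that the class is closed under
these limits. For (DP), the \emph{mirror symmetry} $u(x,t)\mapsto-u(-x,t)$
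preserves solutions and admissibility, and it exchanges the roles of $\om_+$ and
$\om_-$.

\smallskip
Our use of minors parallels the work of Delvaux and L\'opez \cite{DL} on high order
three-term recursions. They study a characteristic polynomial as the first member
of a hierarchy of minors. Consecutive minors have their zeros on complementary
stars, and the resulting interlacing and normal family estimates lead to ratio
asymptotics. In our setting there are three free solutions, of sizes $e^x$, $1$
and $e^{-x}$. The transfer matrix across $\om$ has leading minors $A(z)$, $A(-z)$
and $1$, and for $\om\geq0$ the first two have their zeros on opposite
half-lines. An eigenfunction does not decay to the right: it continues as the
middle solution, and so it feels every piece of the momentum there, however
distant. Each piece multiplies it by the ratio $A(-z)/A(z)$ of two consecutive
minors of that piece. The location of the zeros guarantees that this ratio does
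not vanish at a positive eigenvalue.

We take the viewpoint of consecutive minors from \cite{DL} but need none of its theorems. Two other ideas
are borrowed. Passing to the limit in a proportionality relation between entire
functions goes back to the coupling problem of \cite{ET2}. The extraction of
profiles is concentration compactness \cite{Lions}; Killip and Vi\c{s}an
\cite{KV} combine it with the factorization of a spectral determinant for the
Korteweg-de Vries equation.

\smallskip
We now define the relevant functions. To an admissible $\om$ we attach a measure
$\nu$ on the set of intervals $[\alpha,\beta]$, $\alpha\leq\beta$, and a kernel
$K$ with $K(s)=0$ for $s\leq0$:
\begin{itemize}
\item[(DP)] $\nu$ is the image of $\om$ under $x\mapsto[x,x]$, and
$K(s)=(1-e^{-s})^2$ for $s>0$.
\item[(N)] $\nu$ is the image of $e^{-|x-y|}\ud\om(x)\ud\om(y)$ under
$(x,y)\mapsto[x\wedge y,x\vee y]$, and $K(s)=1-e^{-2s}$ for $s>0$.
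\end{itemize}
Here $\wedge$ and $\vee$ denote minimum and maximum. The \emph{characteristic
function} is
\begin{equation}\label{def:A}
A_\om(z):=1+\sum_{j=1}^\infty(-z)^j\int\prod_{i=1}^{j-1}K(\alpha_{i+1}-\beta_i)
\prod_{i=1}^j\ud\nu(\alpha_i,\beta_i).
\end{equation}
The integrand vanishes unless each interval lies strictly to the left of the
next one. We call such a tuple a \emph{chain}, and the factors $K$ its
\emph{links}. Define $f_\om(x,z)$ by the same series with the extra link
$K(x-\beta_j)$ in the integrand, and $g_\om(x,z)$ with the extra link
$K(\alpha_1-x)$. We drop the subscript $\om$ when it is clear. For $z\neq0$,
define the \emph{Wronskian minor}
\begin{equation}\label{def:W}
W(x,z):=\begin{cases}
\dfrac{2f(x,z)g(x,-z)+f_x(x,z)g(x,-z)-f(x,z)g_x(x,-z)}{2z}&\text{for (DP)},\\[3mm]
\displaystyle\int e^{-|x-y|}f(x\wedge y,z)\,g(x\vee y,-z)\ud\om(y)&\text{for (N)}.
\end{cases}
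\end{equation}
The mirror symmetry replaces $A(z)$ by $A(-z)$. Also,
\begin{equation}\label{opposite}
A_\om(-r)\geq1\qquad\text{if }\om\geq0\text{ and }r\geq0.
\end{equation}

\begin{lemma}\label{lemma:basic}
The functions $A-1$, $f-1$, $g-1$, and for (DP) also $f_x$, $g_x$, are entire in
$z$ and bounded by $e^{|z|\|\nu\|}-1$. For bounded $z$ and $\|\nu\|$ they are
Lipschitz functions of $\nu$ in the total variation norm. If $\om_n\to\om$
weakly, then these functions and $W$ converge locally uniformly. Moreover,
$g\to1$ as $x\to+\infty$, while $f\to1$ (and $f_x\to0$ for (DP)) as
$x\to-\infty$.
\end{lemma}

\begin{proof}
The function $K$, and for (DP) also $K'$, is Lipschitz with values in $[0,1]$. In
a chain we have $\alpha_1<\cdots<\alpha_j$, so the $j$th integral is at most
$\|\nu\|^j/j!$ in modulus. Adding $\nu'$ to $\nu$ changes it by at most
$((\|\nu\|+\|\nu'\|)^j-\|\nu\|^j)/j!$. Weak convergence of $\om_n$ implies that of
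$\nu_n$. All claims now follow term by term.
\end{proof}

\section{Statement of results}

\subsection{Resolution into peakons}

\begin{theorem}\label{theorem:main} (Soliton resolution:)
Let $u$ be the solution of (DP) or (N) with admissible initial measure $\om(0)$.
There exist a finite or countable set $\C\subset\R\setminus\{0\}$ with
$\sum_{c\in\C}|p(c)|<\infty$, and real numbers $\xi_c$, such that
\begin{equation}\label{resolution}
\lim_{t\to\infty}\Big\|u(\cdot,t)-\sum_{c\in\C}p(c)\,e^{-|\,\cdot\,-ct-\xi_c|}
\Big\|_{W^{1,1}(\R)}=0.
\end{equation}
The set $\C$ is finite if and only if $\om(0)$ has finite support.
\end{theorem}

The proof is given in Section~\ref{subsection:main}. It also shows that the
difference in \eqref{resolution} is bounded in $W^{1,\infty}$. Hence it tends to
zero uniformly and in every $W^{1,q}$ with $1\leq q<\infty$, in particular in
$H^1$.

\begin{corollary}
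If $u\not\equiv0$ in Theorem~\ref{theorem:main}, then
$\|u(\cdot,t)\|_{H^{3/2}}\to\infty$ as $t\to\infty$.
\end{corollary}

Indeed, for $c\in\C$ the translates $u(\cdot+ct,t)$ converge in the sense of
distributions to a peakon, which is not in $H^{3/2}$.

\begin{remark}
Some restriction on the signs is needed. If positive momentum lies to the left of
negative momentum, then solutions of (DP) can break in finite time \cite{LY}. We
do not consider their continuation as shock waves.
\end{remark}

\subsection{Speeds and phases}

\begin{proposition}\label{prop:spec} (Eigenvalues and norming constants:)
Let $\om$ be admissible.
\begin{itemize}
\item[(a)] All zeros of $A_\om$ are real and simple.
\item[(b)] For each zero $\lam$ there is a unique real number $b_\om(\lam)$ with
\begin{equation}\label{coupling}
W_\om(x,\lam)=b_\om(\lam)\,e^{-x}g_\om(x,\lam),\qquad x\in\R.
\end{equation}
If $\om_n\to\om$ weakly and $\lam_n\to\lam$ with $A_{\om_n}(\lam_n)=0$, then
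$b_{\om_n}(\lam_n)\to b_\om(\lam)$.
\item[(c)] If $\lam>0$, then $b_\om(\lam)\neq0$.
\end{itemize}
\end{proposition}

We prove Prop.~\ref{prop:spec} in Section~\ref{subsection:spec}.

\begin{theorem}\label{theorem:phases} (Speeds and phases:)
In Theorem~\ref{theorem:main}, write $A=A_{\om(0)}$ and $b=b_{\om(0)}$. Then
$A(z)=\prod_{c\in\C}(1-cz)$, and for positive $c\in\C$,
\begin{equation}\label{phase}
e^{\xi_c}=\frac{b(1/c)}{p(c)}\prod_{c'\in\C,\ c'>c}\frac{c-c'}{c+c'}
\prod_{c'\in\C,\ c'<c}\frac{c}{c-c'}.
\end{equation}
The phases for negative $c$ follow by the mirror symmetry.
\end{theorem}

For finitely many positive peakons this agrees with \cite{LS,HLS}.
Theorem~\ref{theorem:phases} is proved together with Theorem~\ref{theorem:main}.

\subsection{Trains that occur}

For positive momenta, summability is the only constraint on the asymptotic state.

\begin{theorem}\label{theorem:onto}
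Let $\C\subset(0,\infty)$ satisfy $\sum_{c\in\C}p(c)<\infty$, and let
$(\xi_c)_{c\in\C}$ be arbitrary real numbers. Then there is a finite positive
measure $\om(0)$ for which \eqref{resolution} holds.
\end{theorem}

This is shown in Section~\ref{subsection:onto}. We do not address the uniqueness
of $\om(0)$.

\subsection{Outline of the paper}

Section~\ref{section:discrete} identifies $W$ as a minor and proves interlacing
for discrete measures. Section~\ref{section:zeros} passes to general measures and
compares the zeros of $A$ with the mass of $\om$. Section~\ref{section:normal}
describes the minors of a measure that splits into distant pieces. Time enters in
Section~\ref{section:flow}, and Section~\ref{section:proofs} contains the proofs
of the three theorems.

\section{Wronskian minors and interlacing}
\label{section:discrete}

In this section $\om=\sum_jp_j\delta_{x_j}$ is discrete and admissible. We write
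$[F]$ for the jump of a function $F$ at an atom, and $\langle F\rangle$ for the
mean of its one-sided limits.

\subsection{The spectral problems}

The spectral problems are those of \cite{LS,HLS}:
\begin{itemize}
\item[(DP)] $\psi\in C^1$ satisfies $\psi'''=\psi'$ between the atoms, and
$[\psi'']=-2zp_j\psi$ at $x_j$.
\item[(N)] $\psi$ is continuous, $\psi''=\psi$ and $\chi'=0$ between the atoms,
and $[\chi]=p_j\psi$, $[\psi']=-4zp_j\langle\chi\rangle$ at $x_j$.
\end{itemize}
A solution is determined by its restriction to any open interval. Let $\psi_-$ be
the solution equal to $e^x$ to the left of $\supp\om$, and $\psi_+$ the one equal
to $e^{-x}$ to the right of it. For (N) we take $\chi_\mp=0$ on these respective
half-lines. Then
\begin{equation}\label{volterra}
\psi_-(x)=\begin{cases}
e^x-2z\int_{y<x}(\cosh(x-y)-1)\,\psi_-(y)\ud\om(y)&\text{for (DP)},\\[1mm]
e^x-4z\int_{y<x}\sinh(x-y)\,\langle\chi_-\rangle(y)\ud\om(y)&\text{for (N)}.
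\end{cases}
\end{equation}
Iterate this equation, and note that $(x,z,\chi)\mapsto(-x,-z,-\chi)$ turns the
spectral problem into the one for the reflected measure. We obtain
\begin{equation}\label{jost}
\psi_-(x)=e^xf(x,z),\qquad \psi_+(x)=e^{-x}g(x,-z).
\end{equation}
Put $B(z):=\int\psi_-\ud\om$. To the right of the support we have, for some
$E=E(z)$,
\begin{equation}\label{right}
\psi_-=Ae^x+2zB+Ee^{-x}\ \text{ for (DP)},\qquad
\psi_-=Ae^x+Ee^{-x},\ \ \chi_-=B\ \text{ for (N)}.
\end{equation}

\begin{lemma}\label{lemma:minor}
If $A(\lam)=0$, then $W(x,\lam)=B(\lam)e^{-x}g(x,\lam)$.
\end{lemma}

\begin{proof}
For (DP), \eqref{def:W} and \eqref{jost} give
$2zW=w:=\psi_-'\psi_+-\psi_-\psi_+'$. The derivative
$w'=\psi_-''\psi_+-\psi_-\psi_+''$ is continuous. The function
$w''-w=\psi_-''\psi_+'-\psi_-'\psi_+''$ is constant between the atoms and jumps by
$2zp_jw$. So $W$ solves the spectral problem with parameter $-z$. To the right of
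the support, $W=A/z+Be^{-x}$.

For (N) we have $W=\chi_-\psi_+-\psi_-\chi_+$, which is continuous. Let
$\widetilde\chi:=-w/(4z)$, with $w$ as above. The rule
$[FG]=[F]\langle G\rangle+\langle F\rangle[G]$ gives $[\widetilde\chi]=p_jW$ and
$[W']=4zp_j\langle\widetilde\chi\rangle$. So $(W,\widetilde\chi)$ solves the
problem with parameter $-z$. To the right of the support, $W=Be^{-x}$ and
$\widetilde\chi=-A/(2z)$.

In both cases, at $z=\lam$ we have found $B(\lam)$ times the solution $\psi_+$
with parameter $-\lam$.
\end{proof}

\subsection{Interlacing}

For positive measures, the location of the zeros and the signs of $B$ in the next
proposition are known from \cite{LS,HLS}, where oscillatory kernels are used. We
give a direct proof that allows negative atoms.

\begin{proposition}\label{prop:interlace}
Suppose that $\om$ has $N_+$ positive and $N_-$ negative atoms. Then $A$ has
degree $N_++N_-$, with $N_+$ positive and $N_-$ negative zeros, all simple. If
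$\lam_1<\lam_2<\cdots$ are the positive zeros, then
\begin{equation}\label{signs}
(-1)^{k-1}B(\lam_k)>0,\qquad
(-1)^{k-1}f(x,\lam_k)>0\quad\text{for }x\geq\max\supp\om.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{def:A}, the degree is as stated and the leading coefficient has sign
$(-1)^{N_+}$. Suppose that $N_+\geq1$ and let $p\delta_X$ be the rightmost atom.
Denote by $A^\circ,B^\circ$ the functions for the measure without this atom. By
\eqref{volterra},
\begin{equation}\label{addatom}
A=A^\circ-zh,\qquad h:=\begin{cases}
pe^{-X}\psi_-(X)&\text{for (DP)},\\
2pe^{-X}\langle\chi_-\rangle(X)=pe^{-X}(2B^\circ+p\psi_-(X))&\text{for (N)},
\end{cases}
\end{equation}
and $\psi_-(X)$ is the same for both measures.

We claim that at a positive zero $\lam$ of $A$, the numbers $B$, $h$ and
$\psi_-(x)$, $x\geq X$, are nonzero and have a common sign.

For (DP), suppose not. Then by \eqref{right} there are $Y\in[X,\infty]$ and
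$E\neq0$ such that $\psi_-=E(e^{-x}-e^{-Y})$ for $x\geq X$. Solving leftwards,
\[
\frac{\psi_-(x)}E=e^{-x}-e^{-Y}
+2\lam\int_{y>x}(\cosh(y-x)-1)\frac{\psi_-(y)}E\ud\om(y).
\]
Let $a$ be the leftmost positive atom. Passing the atoms one at a time, we get
$\psi_-/E\geq0$ and $\psi_-'/E<0$ on $[a,X]$. But $\om\leq0$ to the left of $a$,
so \eqref{volterra} gives $\psi_-(a)>0$ and $\psi_-'(a)>0$. This is a
contradiction.

For (N), consider for $s=\pm1$ the inequalities
\begin{equation}\label{cone}
s\psi_-\geq0,\qquad s\psi_-'\leq0,\qquad s\chi_-\leq0.
\end{equation}
As $\lam>0$, the spectral problem propagates them to the left. They fail to the
left of the support, so they fail at every point that is not an atom. For $x>X$
we have $\psi_-'=-\psi_-$. Hence $\psi_-$ and $\chi_-=B$ are nonzero there and
have a common sign $s$. If $s\langle\chi_-\rangle(X)\leq0$, then the jump
relations would give \eqref{cone} just to the left of $X$. So $sh>0$, and the
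claim is proved.

Now use induction on the total number of atoms. Let $\mu_1<\cdots<\mu_{N_+-1}$ be
the positive zeros of $A^\circ$. By \eqref{addatom} and the induction hypothesis,
$A(\mu_k)$ has sign $(-1)^k$. Since $A(0)=1$ and $A$ has sign $(-1)^{N_+}$ near
$+\infty$, it has a zero in each of the $N_+$ intervals $(\mu_{k-1},\mu_k)$, where
$\mu_0=0$ and $\mu_{N_+}=\infty$. The same argument for the mirror image gives
$N_-$ distinct negative zeros. This accounts for all zeros. Finally,
$\lam_kh(\lam_k)=A^\circ(\lam_k)$ has sign $(-1)^{k-1}$, so the claim gives
\eqref{signs}.
\end{proof}

\section{Zeros of the characteristic function}
\label{section:zeros}

Every admissible $\om$ is the weak limit of discrete admissible measures $\om_n$
with $\|\om_n\|\leq\|\om\|$ and $\ell(\om_n)\leq3\ell(\om)$. To see this, restrict
$\om$ to $[-n,n]$ and move its mass by at most $1/n$ onto a grid, with $\om_-$
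moving strictly to the left and $\om_+$ to the right. We use these approximations
throughout.

\subsection{Proof of Proposition~\ref{prop:spec}}
\label{subsection:spec}

The zeros are real by Prop.~\ref{prop:interlace} and Hurwitz' theorem. Each zero
$\lam$ is a limit of zeros $\lam_n$ of $A_{\om_n}$. Choose $x$ with
$g_\om(x,\lam)\neq0$. Lemmas~\ref{lemma:basic} and \ref{lemma:minor} show that
$B_{\om_n}(\lam_n)$ converges, and then that \eqref{coupling} holds for all $x$.
Evaluation at the same point gives uniqueness and continuity in (b).

For (c) it suffices to find $x$ with $W(x,\lam)>0$. Note that $\om_+\neq0$, since
otherwise $A(\lam)\geq1$. If $\om_-\neq0$, take $x$ with
$\sup\supp\om_-\leq x\leq\inf\supp\om_+$. The series then give, term by term,
\[
f(x,\lam)\geq1,\qquad f_x(x,\lam)\geq0,\qquad
g(x,-\lam)\geq1,\qquad g_x(x,-\lam)\leq0,
\]
and so $W(x,\lam)>0$. If $\om_-=0$, then $g(\cdot,-\lam)$ is bounded,
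nonincreasing and at least $1$. By the behavior of $f$ at $-\infty$, both
expressions in \eqref{def:W} are positive for $x$ sufficiently negative.

A multiple positive zero $\lam$ would be the limit of two consecutive zeros of
$A_{\om_n}$. The values of $B_{\om_n}$ at these zeros have opposite signs by
\eqref{signs}, and both tend to $b_\om(\lam)$. This contradicts (c). Negative
zeros are simple by the mirror symmetry. \qed

\subsection{Trace formula and bounds for the zeros}

\begin{lemma}\label{lemma:trace}
If $\om\geq0$, then $A(z)=\prod_k(1-z/\lam_k)$ with $\lam_k>0$, and
$\sum_k1/\lam_k=\|\nu\|$. The number of zeros equals the number of points in
$\supp\om$ if the latter is finite, and is infinite otherwise.
\end{lemma}

\begin{proof}
The zeros are positive by \eqref{opposite}. For discrete measures the trace
formula is the first coefficient of \eqref{def:A}, so in general
$\sum1/\lam_k\leq\|\nu\|$ by Fatou's lemma. Hadamard's theorem gives
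$A(z)=e^{az}\prod(1-z/\lam_k)$ with $a$ real. By \eqref{opposite}, we will have
$a=0$ once we show that $\log A(-r)=o(r)$ as $r\to+\infty$.

Let $0<\eps<1$. Choose $R$ with $\nu(\{|\alpha|>R\})\leq\eps$, and divide $[-R,R]$
into $L$ cells of length $\eta$, where $K(\eta)\leq\eps$. The members of a chain
whose left endpoints lie in one cell are consecutive, and the links between them
are at most $\eps$. So if $j'$ members have $|\alpha_i|\leq R$, the product of the
links is at most $\eps^{j'-L}$. Hence
$A(-r)\leq\eps^{-L}\exp(r\eps(1+\|\nu\|))$, as required.

The last statement holds because the $j$th coefficient of $A$ is nonzero exactly
when the support has at least $j$ points.
\end{proof}

For a single positive atom we have
\begin{equation}\label{single}
\om=p(c)\delta_\xi\quad\Longrightarrow\quad
A_\om(z)=1-cz,\qquad b_\om(1/c)=p(c)e^\xi.
\end{equation}

\begin{lemma}\label{lemma:compare} (Interlacing for $\om$ and $\om_+$:)
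For (DP), let $\lam_k$ and $\mu_k$ be the $k$th positive zeros of $A_\om$ and
$A_{\om_+}$, with the value $\infty$ if there is no such zero. Then
$\lam_k\leq\mu_{k+1}$.
\end{lemma}

\begin{proof}
By Hurwitz' theorem we may assume that $\om$ is discrete and $\om_-\neq0$. Cutting
each chain at its last negative atom gives
\[
A_\om(z)=A_{\om_+}(z)+z\int f_\om(y,z)\,g_{\om_+}(y,z)\ud\om_-(y).
\]
On $\supp\om_-$ we have $f_\om(y,\mu_k)\geq1$. Moreover $g_{\om_+}(y,\mu_k)$ has
sign $(-1)^{k-1}$ there, by \eqref{signs} for the reflection of $\om_+$. So
$A_\om$ changes sign between any two consecutive $\mu_k$.
\end{proof}

\begin{lemma}\label{lemma:thin}
There is an absolute constant $\kappa>0$ such that every zero of $A_\om$ satisfies
$|\lam|\geq\kappa\,\ell(\om)^{-d}$.
\end{lemma}

\begin{proof}
Again we may assume that $\om$ is discrete. Let $S>0$ be the maximum of
$e^{-x/2}|\psi_-(x)|$ over the atoms, and note that
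$\int e^{-|x-y|/2}\ud|\om|(y)\leq6\ell(\om)$. Subtract $A(\lam)e^x=0$ from
\eqref{volterra}. For (DP) this gives
\[
\psi_-(x)=\lam\int_{y\geq x}e^{x-y}\psi_-(y)\ud\om(y)
+\lam\int_{y<x}(2-e^{y-x})\psi_-(y)\ud\om(y),
\]
so $S\leq12|\lam|\ell(\om)S$. For (N) it gives
$\psi_-(x)=2\lam\int e^{-|x-y|}\langle\chi_-\rangle(y)\ud\om(y)$. Since
$e^{-y/2}|\langle\chi_-\rangle(y)|\leq6\ell(\om)S$, we get
$S\leq72|\lam|\ell(\om)^2S$.
\end{proof}

\subsection{The mass for the Novikov equation}

The mass $\|\om\|$ is not conserved by (N). We compare it with
\begin{equation}\label{def:T}
T(\om):=\sum_k\lam_k^{-1/2}=\frac1{2\pi}\int_0^\infty\log A_\om(-r)\,r^{-3/2}\ud r,
\end{equation}
where the equality follows from Lemma~\ref{lemma:trace}.

\begin{lemma}\label{lemma:T}
For (N) there is an absolute constant $C$ with
$C^{-1}\|\om\|\leq T(\om)\leq C\|\om\|$.
\end{lemma}

\begin{proof}
For $n\in\mathbb Z$ put $I_n=[n,n+1)$, $m_n=\om(I_n)$ and $M_n=\sup_{I_n}u_\om$.
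Then $m_n\leq eM_n$ and $\sum M_n\leq e\int u_\om\ud x=2e\|\om\|$.

For the lower bound, keep only the chains whose members lie in distinct cells
$I_n$ with $n$ even. This gives
$A(-r)\geq\prod_{n\text{ even}}(1+e^{-1}K(1)\,r\,m_n^2)$. The same holds for odd
$n$, and we insert both inequalities in \eqref{def:T}.

For the upper bound, consider chains of length $j\geq2$ with all
$\alpha_i\in I_n$. Their first $j-1$ members lie in $I_n$ and come from pairs
$(x_i,y_i)$ with both $x_i$ and $y_i$ strictly increasing. These members
contribute a measure of at most $(m_n^{j-1}/(j-1)!)^2$. The last member
contributes at most $\nu(\{\alpha\in I_n\})\leq2m_nM_n$. The gaps add up to at
most $1$ and $K(s)\leq2s$, so the product of the links is at most
$(2/(j-1))^{j-1}$. Thus the integral over these chains is at most
$(C_0M_n^2)^j/(j!)^3$ with $C_0$ absolute, and this also holds for $j=1$.

Group the members of an arbitrary chain according to the cell of $\alpha_i$, and
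bound the links between groups by $1$. With $s_n=C_0rM_n^2$ we obtain
\[
\log A(-r)\leq\sum_n\log\sum_{j\geq0}\frac{s_n^j}{(j!)^3}
\leq\sum_n\min\{s_n,3s_n^{1/3}\}.
\]
The $n$th term contributes a fixed finite multiple of $M_n$ to \eqref{def:T}.
\end{proof}

\section{Normal families and factorization of the minors}
\label{section:normal}

Let $\om_n$ be admissible, with $\|\om_n\|$ bounded and $\om_n\to\rho$ vaguely. If
$R_n\to\infty$ slowly enough, then $\limsup|\om_n|([-R_n,R_n])\leq\|\rho\|$, so the
restriction of $\om_n$ to the \emph{window} $[-R_n,R_n]$ converges weakly to
$\rho$. Fix any such sequence $R_n$. Let $\om_n^L$ and $\om_n^R$ be the
restrictions of $\om_n$ to $(-\infty,-R_n)$ and $(R_n,\infty)$, and let
$A_n^L,A_n^R$ be their characteristic functions. These form normal families by
Lemma~\ref{lemma:basic}.

\begin{lemma}\label{lemma:split} (Factorization:)
Locally uniformly in $x$ and $z$ (with $z\neq0$ in the last line),
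\begin{gather*}
A_{\om_n}=A_n^LA_\rho A_n^R+o(1),\qquad A_{\om_n^L+\om_n^R}=A_n^LA_n^R+o(1),\\
f_{\om_n}=A_n^Lf_\rho+o(1),\qquad g_{\om_n}=A_n^Rg_\rho+o(1),\\
W_{\om_n}(x,z)=A_n^L(z)A_n^R(-z)W_\rho(x,z)+o(1).
\end{gather*}
\end{lemma}

\begin{proof}
The mass of $\om_n$ in the two gaps $R_n/2\leq|x|\leq R_n$ tends to zero; delete
it. For (N), also delete from $\nu_n$ the intervals that cross a gap, whose
measure is $O(e^{-R_n/2})$. By Lemma~\ref{lemma:basic} this changes each series by
$o(1)$.

Every chain now consists of a left, a central and a right chain, any of which may
be empty, and every such triple forms a chain. A link across a gap equals
$1+o(1)$, uniformly, and its derivative is $o(1)$. The same holds for a link from
an outer chain to a point $x$ in a compact set. Replacing these links by $1$ turns
each series into a product of series. The central measure tends weakly to $\rho$.
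This proves the first four formulas, and for (DP) also their $x$-derivatives. The
last formula follows from \eqref{def:W}; for (N) we use that the integrand is
$O(e^{-|x-y|})$ uniformly in $n$.
\end{proof}

The next result is the central step of the paper.

\begin{proposition}\label{prop:ratio} (Limits of norming constants:)
Assume in addition that $\rho_-=0$ and $\rho\neq0$. Suppose that
$A_{\om_n}\to A$ locally uniformly, and that each zero of $A$ is simple and is a
zero of $A_{\om_n}$ for large $n$. Pass to a subsequence with $A_n^L\to A^L$ and
$A_n^R\to A^R$. Then $A=A^LA_\rho A^R$, and for every zero $\lam$ of $A_\rho$,
\begin{equation}\label{ratio}
\lim_{n\to\infty}b_{\om_n}(\lam)=b_\rho(\lam)\,A^L(\lam)\,
\frac{A^R(-\lam)}{A^R(\lam)}\in\R\setminus\{0\}.
\end{equation}
\end{proposition}

\begin{proof}
The factorization is Lemma~\ref{lemma:split}. Since $\lam$ is a simple zero of
$A$, we have $A^L(\lam)A^R(\lam)\neq0$. Choose $x$ with $g_\rho(x,\lam)\neq0$ and
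pass to the limit in \eqref{coupling} for $\om_n$. This gives the equality in
\eqref{ratio}.

As $\rho\geq0$, we have $\lam>0$, and so $b_\rho(\lam)\neq0$. For large $n$, the
positive part of $\om_n$ has mass in a fixed bounded interval. By admissibility
$\om_n^R\geq0$, so $A^R(-\lam)\geq1$ by \eqref{opposite}.
\end{proof}

We write $\tau_a\om$ for $\om$ shifted to the left by $a$. From the definitions,
\begin{equation}\label{shift}
A_{\tau_a\om}=A_\om,\qquad b_{\tau_a\om}(\lam)=e^{-a}b_\om(\lam).
\end{equation}

\section{Time evolution}
\label{section:flow}

We use two facts from \cite{DHH,LS} for (DP) and from \cite{HW,HLS} for (N); see
also \cite{LSsurvey}. First, $\om(t)=\sum p_j(t)\delta_{x_j(t)}$, with distinct
$x_j$, solves \eqref{weak} if
\begin{equation}\label{ode}
\dot x_j=u(x_j)^d,\qquad
\dot p_j=-(3-d)\,p_j\,u(x_j)^{d-1}\langle u_x\rangle(x_j).
\end{equation}
Second, along \eqref{ode},
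\begin{equation}\label{lax}
\dot A(z)=0,\qquad \dot B(z)=\frac{B(z)-A(z)B(0)}z.
\end{equation}
The function called $B$ in \cite{LS} is our $2zB$. The identities \eqref{lax} are
polynomial in the $p_j$, so they hold for all signs.

\begin{proposition}\label{prop:flow}
For admissible $\om(0)$ there is a unique solution of \eqref{weak}. Its measures
$\om(t)$ have admissible decompositions for which $\sup_t\|\om(t)\|<\infty$ and
\begin{equation}\label{separate}
J(t):=\iint e^{-|x-y|}\ud\om_+(t)(x)\ud\om_-(t)(y)\to0,\qquad t\to\infty.
\end{equation}
The function $A=A_{\om(t)}$ is independent of $t$, and at its zeros
\begin{equation}\label{linear}
b_{\om(t)}(\lam)=e^{t/\lam}\,b_{\om(0)}(\lam).
\end{equation}
\end{proposition}

\begin{proof}
Start with discrete data. As long as \eqref{ode} has a solution with distinct
$x_j$, the signs of the $p_j$ are preserved. For (DP) we compute
\begin{equation}\label{decay}
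\frac{\mathrm d}{\mathrm dt}\|\om\|
=2\sum_{x_i<x_j}e^{x_i-x_j}\,(|p_j|p_i-|p_i|p_j)=-4J\leq0.
\end{equation}
For (N), Lemma~\ref{lemma:T} and \eqref{lax} give
$\|\om(t)\|\leq C^2\|\om(0)\|$. In both cases $|u|,|u_x|\leq\|\om\|$. So
$\dot x_j$, $\dot p_j/p_j$ and the logarithmic derivatives of the distances between
atoms are bounded in terms of $\|\om(0)\|$ alone. Hence the solution is global.
Furthermore $J$ is uniformly Lipschitz, $\int_0^\infty J\ud t\leq\|\om(0)\|/4$, and
\eqref{lax} gives \eqref{linear}.

For general data take discrete approximations. By the bounds just obtained, the
measures $\om_{n,\pm}(t)$ are tight on bounded time intervals, and their integrals
against a bounded Lipschitz function are uniformly Lipschitz in $t$. A subsequence
therefore converges weakly for every $t$, to an admissible $\om(t)$. The map
$y\mapsto e^{-|\cdot-y|}$ is bounded and Lipschitz from $\R$ to $W^{1,1}$. So the
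functions $u_n(\cdot,t)$ converge in $W^{1,1}$, and the limit is a solution. The
statements on $A$ and $b$ pass to the limit by Lemma~\ref{lemma:basic} and
Prop.~\ref{prop:spec}(b). The limiting $J$ is Lipschitz and integrable, which gives
\eqref{separate}.

For uniqueness we follow Constantin and Molinet \cite{CM}. Let $u,v$ be solutions
and put $D(t)=\|u-v\|_{W^{1,1}}$. On a bounded time interval, both
$\|\mathcal N(u)-\mathcal N(v)\|_{W^{1,1}}$ and $\|(u-v)_t\|_{L^1}$ are $O(D)$. The
function $w=u_x-v_x$ satisfies
\[
w_t+(u^dw)_x=\big(\mathcal N(u)-\mathcal N(v)-(u^d-v^d)v_x\big)_x.
\]
The right hand side is a measure of total variation $O(D)$, because $v_{xx}$ is a
finite measure and $\|u-v\|_\infty\leq D$. A continuity equation with Lipschitz
velocity does not increase total variation. Hence
$D(t)\leq D(0)+C'\int_0^tD(s)\ud s$, and Gronwall's lemma applies.
\end{proof}

From now on, $\C:=\{1/\lam\mid A(\lam)=0\}$.

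\begin{lemma}\label{lemma:mass}
We have $\sum_{c\in\C}|p(c)|<\infty$. For (DP),
$\lim_{t\to\infty}\|\om(t)\|=\sum_{c\in\C}|c|$.
\end{lemma}

\begin{proof}
For (N) use Lemma~\ref{lemma:T}. For (DP), a chain for $\om(t)$ is a chain for
$-\om_-(t)$ followed by one for $\om_+(t)$. Since $0\leq1-K(s)\leq2e^{-s}$ for
$s\geq0$, replacing the link between the two by $1$ gives
\[
A(z)=A_{\om_+(t)}(z)\,A_{\om_-(t)}(-z)+O(J(t)),
\]
locally uniformly in $z$. The first factor has only positive zeros $\mu_k(t)$, and
the second has only negative zeros. With the conventions of
Lemma~\ref{lemma:compare}, Hurwitz' theorem and \eqref{separate} give
$1/\mu_k(t)\to1/\lam_k$ for each $k$.

By Lemma~\ref{lemma:trace}, $\|\om_+(t)\|=\sum_k1/\mu_k(t)$. Fatou's lemma shows
that $\sum_k1/\lam_k<\infty$. Lemma~\ref{lemma:compare} gives
$1/\mu_{k+1}(t)\leq1/\lam_k$, so $\|\om_+(t)\|\to\sum_k1/\lam_k$ by dominated
convergence. The negative part is treated by the mirror symmetry.
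\end{proof}

\section{Soliton resolution}
\label{section:proofs}

\subsection{Proofs of Theorems~\ref{theorem:main} and \ref{theorem:phases}}
\label{subsection:main}

We first determine all possible local limits of the solution.

\begin{lemma}\label{lemma:profile}
Suppose that $t_n\to\infty$ and $\tau_{x_n}\om(t_n)\to\rho$ vaguely, with
$\|\rho\|>0$. Then $\rho=p(c)\delta_\xi$ and $\|\rho\|=|p(c)|$ for some $c\in\C$
and $\xi\in\R$. Moreover, $x_n-ct_n$ is bounded along a subsequence.
\end{lemma}

\begin{proof}
By \eqref{separate}, one of $\rho_\pm$ vanishes. By the mirror symmetry we may
assume that $\rho_-=0$. Prop.~\ref{prop:ratio} applies, because all the translates
have the same characteristic function $A$. Together with \eqref{shift} and
\eqref{linear}, it shows that along a subsequence
\[
b_{\om(0)}(\lam)\,e^{t_n/\lam-x_n}
\]
has a finite nonzero limit for \emph{every} zero $\lam$ of $A_\rho$. Since
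$t_n\to\infty$, this cannot happen for two different $\lam$. By
Lemma~\ref{lemma:trace}, $\rho$ is a single atom, and \eqref{single} identifies its
mass.
\end{proof}

Let $t_n\to\infty$ be arbitrary. After passing to a subsequence,
$\tau_{ct_n}\om(t_n)$ has a vague limit for each $c\in\C$. By
Lemma~\ref{lemma:profile} this limit is either zero or $p(c)\delta_{\xi_c}$, with
the same $c$. Let $\mathcal S$ be the set of those $c$ for which it is nonzero. At
this stage $\mathcal S$ and $\xi_c$ may depend on the sequence.

For a finite set $F\subset\mathcal S$, let $\om_n^F$ be obtained from $\om(t_n)$ by
deleting the windows $|x-ct_n|\leq R_n$, $c\in F$. Here $R_n=o(t_n)$ grows slowly
enough for Section~\ref{section:normal} to apply at each window. Removing the
windows one at a time, Lemma~\ref{lemma:split} gives
\begin{equation}\label{remove}
A_{\om_n^F}(z)\to A(z)\Big/\prod_{c\in F}(1-cz),
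\end{equation}
locally uniformly in the plane.

\medskip\noindent\emph{Every speed occurs.}
Let $\eps>0$ and take $F=\{c\in\mathcal S\mid|p(c)|>\eps\}$. We claim that
$\ell(\om_n^F)\leq2\eps$ for large $n$. Otherwise, along a subsequence there are
points $x_n$ with $|\om_n^F|([x_n,x_n+1])>2\eps$. Then $|x_n-ct_n|\to\infty$ for all
$c\in F$. Apply Lemma~\ref{lemma:profile} to a vague limit of
$\tau_{x_n}\om(t_n)$. It provides $c\in\C$ with $|p(c)|\geq2\eps$ such that
$x_n-ct_n$ is bounded along a subsequence. But then $c\in\mathcal S$, hence
$c\in F$, a contradiction.

By Lemma~\ref{lemma:thin} and Hurwitz' theorem, the limit in \eqref{remove} has no
zeros in $|z|<\kappa(2\eps)^{-d}$. So the reciprocal of every zero of $A$ in this
disk belongs to $\mathcal S$. Letting $\eps\to0$ we find $\mathcal S=\C$.

\medskip\noindent\emph{No mass is left over.}
For every finite $F\subset\C$,
\begin{equation}\label{rest}
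\limsup_{n\to\infty}\|\om_n^F\|\leq C\eps_F,\qquad
\eps_F:=\sum_{c\in\C\setminus F}|p(c)|.
\end{equation}
For (DP) this follows from Lemma~\ref{lemma:mass}, since the mass in the window at
$ct_n$ tends to $|c|$. For (N) we have $\om_n^F\leq\om(t_n)$, and hence
$1\leq A_{\om_n^F}(-r)\leq A(-r)$ for $r\geq0$. By \eqref{remove},
Lemma~\ref{lemma:trace} and dominated convergence in \eqref{def:T}, we get
$T(\om_n^F)\to\eps_F$. Then Lemma~\ref{lemma:T} gives \eqref{rest}.

After translation, the measure in each window converges weakly to
$p(c)\delta_{\xi_c}$, so its contribution to $u$ converges in $W^{1,1}$. Since
$\|u_\om\|_{W^{1,1}}\leq4\|\om\|$, the norm in \eqref{resolution} at time $t_n$ is
at most $4(C+1)\eps_F+o(1)$. Letting $F$ increase to $\C$ proves
\eqref{resolution} along $t_n$. In the same way, \eqref{remove}, \eqref{rest} and
Lemma~\ref{lemma:basic} give $A(z)=\prod_{c\in\C}(1-cz)$.

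\medskip\noindent\emph{The phases.}
Fix a positive $c\in\C$, put $\lam=1/c$, and let $F$ contain the finitely many
$c'\in\C$ with $c'\geq c$. Apply Prop.~\ref{prop:ratio} to $\tau_{ct_n}\om(t_n)$.
By \eqref{single}, \eqref{shift} and \eqref{linear},
\begin{equation}\label{phase:proof}
b_{\om(0)}(\lam)=p(c)\,e^{\xi_c}A^L(\lam)\frac{A^R(-\lam)}{A^R(\lam)},\qquad
A^L(z)=\frac{A(z)}{(1-cz)A^R(z)}.
\end{equation}
The right hand piece of the measure consists of the windows with $c'>c$ and a part
of $\om_n^F$. Removing these windows and using \eqref{rest}, we obtain
\[
A^R(z)=(1+O(\eps_F))\prod_{c'>c}(1-c'z)
\]
for bounded $z$. Insert this in \eqref{phase:proof} and let $F$ increase to $\C$.
The result is \eqref{phase}.

In particular, the numbers $\xi_c$ do not depend on the sequence; for $c<0$ this
follows by the mirror symmetry. Every sequence $t_n\to\infty$ thus has a
subsequence along which \eqref{resolution} holds with the same $\xi_c$. This proves
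\eqref{resolution}.

Finally, if $\om(0)$ has finite support, then $A$ is a polynomial. If $\om_+(0)$
has infinite support, then $\C$ is infinite by Lemmas~\ref{lemma:trace} and
\ref{lemma:compare}, and the same holds for $\om_-(0)$ by symmetry. \qed

\subsection{Proof of Theorem~\ref{theorem:onto}}
\label{subsection:onto}

We use the solution of the finite inverse problem \cite{LS,HLS}: given
$0<\lam_1<\cdots<\lam_n$ and numbers $b_k$ with $(-1)^{k-1}b_k>0$, there is a
positive measure with $n$ atoms for which $A$ has the zeros $\lam_k$ and
$B(\lam_k)=b_k$.

Write $\C=\{c_1>c_2>\cdots\}$ and $\lam_k=1/c_k$. Define $b_k=b(\lam_k)$ by
\eqref{phase}, so that $(-1)^{k-1}b_k>0$. By Theorem~\ref{theorem:phases}, it
suffices to find a finite positive measure with these zeros and norming constants.
We may assume that $\C$ is infinite.

Let $\om_n$ realize the first $n$ pairs $(\lam_k,b_k)$. Then $\|\om_n\|$ is bounded,
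by Lemma~\ref{lemma:trace} for (DP) and Lemma~\ref{lemma:T} for (N). Moreover,
$A_{\om_n}\to A:=\prod_k(1-c_kz)$. Pass to a subsequence such that $\om_n\to\rho$
vaguely, $A_n^L\to A^L$ and $A_n^R\to A^R$, in the notation of
Section~\ref{section:normal}.

We have $\ell(\om_n^L+\om_n^R)\to0$. Otherwise some translates $\tau_{x_n}\om_n$
with $|x_n|\to\infty$ would have a nonzero vague limit. By Prop.~\ref{prop:ratio}
and \eqref{shift}, some $b_ke^{-x_n}$ would then have a finite nonzero limit along
a subsequence, which is impossible.

Lemmas~\ref{lemma:thin} and \ref{lemma:split} now show that $A^LA^R$ has no zeros.
So $A_\rho$ has the same zeros as $A$, and $A_\rho=A$ by Lemma~\ref{lemma:trace}.
Thus $A^LA^R\equiv1$. Both factors are at least $1$ on the negative half-line by
\eqref{opposite}, so both are identically $1$. Formula \eqref{ratio} gives
$b_\rho(\lam_k)=b_k$ for all $k$, and we take $\om(0)=\rho$. \qed

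\end{document}
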